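\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{{\mathbb A}}\newcommand{\BG}{{\mathbb G}}\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CH}{{\mathcal H}}\newcommand{\CO}{{\mathcal O}}\newcommand{\CP}{{\mathcal P}}
\newcommand{\CS}{{\mathcal S}}\newcommand{\CT}{{\mathcal T}}
\newcommand{\fa}{{\mathfrak a}}\newcommand{\fs}{{\mathfrak s}}
\newcommand{\End}{{\mathrm{End}}}\newcommand{\Mat}{{\mathrm{Mat}}}
\newcommand{\Res}{{\mathrm{Res}}}\newcommand{\tr}{{\mathrm{tr}}}
\newcommand{\bs}{\backslash}\newcommand{\ov}{\overline}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{On the non-vanishing of twisted linear periods attached to extensions of higher degree}
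\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E/F$ be an extension of number fields of degree $d$. For $d=2$, the periods over $GL_m(E)$ of cusp forms on $GL_{dm}$ are those of Waldspurger and Guo-Jacquet, and they vanish unless conditions on $L$-functions are met. We prove that no such condition survives when $E/F$ has a proper intermediate field. Every cuspidal representation of $GL_{dm}$ then has a nonzero period against every character and every cuspidal representation of $GL_m(E)$ allowed by the central characters. The proof shows that the restriction of a cuspidal representation to an intermediate group contains entire families of Eisenstein series.
\end{abstract}

\tableofcontents

\section{\textbf{Introduction}}

Waldspurger's theorem \cite{Wal} decides when a cusp form on $GL_2$ has a nonzero period over the torus of a quadratic extension $E/F$. Following Jacquet's trace formula proof \cite{Jac}, Guo and Jacquet proposed to extend it to the subgroup $GL_m(E)$ of $GL_{2m}$ and of its inner forms \cite{Guo}. Their programme has been pursued with simple trace formulae in \cite{FMW, XZ}, and towards the full trace formula by Li and Chaudouard \cite{Li, CL}. By another method, Matringe-Offen-Yang \cite{MOY} have obtained a non-vanishing criterion for the untwisted period. In this theory a nonzero period is exceptional. The representation must be of symplectic type, a central $L$-value must be nonzero, and there are local sign conditions, whose infinitesimal form is the vanishing statement in \cite{Li}.

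The subgroup in question is the centraliser of a field, and the same period can be written down for an extension of any degree $d$. For $d\geq3$ the subgroup is no longer spherical. There is then no multiplicity one theorem to produce an Euler product, and no comparison of relative trace formulae is known. It is not clear whether a global obstruction remains. This is a local-global question of the kind discussed by Anandavardhanan-Prasad \cite{AP}. The classical general methods allow one of the two representations to vary: Poincar\'e series \cite{PSP} yield some distinguished representation of the large group, and the Burger-Sarnak principle \cite{BS} yields automorphic representations of the subgroup that approximate a given local one. We are interested in the case where both representations are prescribed.

We settle this question for all imprimitive extensions. All automorphic representations below are unitary.

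\begin{thm}[see Section \ref{ssec:deduce}]\label{thm1}
Let $E/F$ be an extension of number fields of degree $d$ which has an intermediate field $F\subsetneq K\subsetneq E$. Let $m\geq1$, $G=GL_{dm}$ and $H=\Res_{E/F}GL_m\subseteq G$. Let $\pi$ be a cuspidal representation of $G(\BA_F)$. Let $\tau$ be either an automorphic character or a cuspidal representation of $H(\BA_F)$. Suppose that the product of the central characters of $\pi$ and $\tau$ is trivial on $\BA_F^\times$. Then there exist $\varphi\in\pi$ and $\varphi'\in\tau$ such that
$$ \int_{\BA_F^\times H(F)\bs H(\BA_F)}\varphi(h)\varphi'(h)\,dh\neq0. $$
\end{thm}

The hypothesis on central characters is clearly necessary, and there is no other hypothesis on $\pi$ or $\tau$, local or global. The theorem applies in particular to every Galois extension of composite degree. For $d=4$, the subgroup $H$ lies in the Guo-Jacquet subgroup $GL_{2m}(K)$ and has a quarter of the dimension of $G$. The period over $GL_{2m}(K)$ vanishes unless $\pi$ is symplectic, whereas the period over $H$ never does. For $m=1$, the theorem says that toric periods attached to imprimitive fields never vanish, whatever the character of the torus. The same method covers other subgroups.

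\begin{thm}[see Section \ref{ssec:deduce}]\label{thm2}
Let $K/F$ be an extension of number fields of degree $r\geq2$ and let $k\geq2$. Let $H\subseteq GL_{k,K}$ be a connected reductive subgroup whose maximal split central torus is the group $Z$ of scalars. Suppose that some complete flag in $K^k$ has stabiliser $Z$ in $H$. Let $\pi$ and $\tau$ be cuspidal representations of $GL_{kr}(\BA_F)$ and $H(\BA_K)$, the product of whose central characters is trivial on $\BA_F^\times$. Then the period over $\BA_F^\times H(K)\bs H(\BA_K)$ is nonzero on $\pi\otimes\tau$.
\end{thm}

The proof goes through the intermediate group $M=GL_k(K)$ and has three steps. First, the restrictions to $M$ of the forms in $\pi$ are not cuspidal, and we exhibit cuspidal data that occur in their constant terms (Proposition \ref{propres}). Secondly, the corresponding spectral coefficients are analytic. Since $L^2([M])$ is multiplicity-free, the closure of these restrictions therefore contains a whole family of Eisenstein series (Lemma \ref{lemspec}). Thirdly, the $H$-period is nonzero on such a family (Proposition \ref{propeis}), and it is continuous enough for this to be transported back to $\pi$ (Proposition \ref{propcont}). The cuspidal spectrum of $M$, about which we know nothing, never has to be examined. The hardest case is $[E:K]=2$. There the Guo-Jacquet obstruction is present on $M$, and we must work with a family of Eisenstein series of symplectic type. Showing that this family occurs requires a second application of the whole argument, to the Shalika coefficients of $\pi$.

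Several ingredients are borrowed. Isolating an orbit of Fourier coefficients by unipotent translations is familiar from the theory of Rankin-Selberg integrals, and we use results of Jacquet-Shalika \cite{JS90} and Gomez-Gourevitch-Sahi \cite{GGS} as inputs. The truncation in Section \ref{seccont} is of the mixed type used in \cite{JLR, Zyd}. The idea of removing boundary terms by a local operator goes back to Kudla-Rallis \cite{KR}.

Our method says nothing about extensions of degree $d\geq3$ without intermediate field, in particular those of odd prime degree. It gives no formula for the period, and we do not treat inner forms of $G$.

Here is the plan of the paper. Section \ref{secnot} fixes notation and proves two general lemmas. The stabilisers that we need are computed in Section \ref{secorb}. In Section \ref{secsta} we state three propositions and deduce the theorems from them. These propositions are proved in Sections \ref{secunf}, \ref{seccont} and \ref{secres}.

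\section{\textbf{Notation and preliminaries}}\label{secnot}

In this section $K$ is an arbitrary number field, $\BA=\BA_K$, and $\psi$ is a nontrivial character of $\BA/K$.

\subsection{Groups and functions}

For a $K$-group $H$ with a central subgroup $Z$, put $[H]=H(K)\bs H(\BA)$ and $[H]_Z=Z(\BA)H(K)\bs H(\BA)$. If $U$ is unipotent, we give $[U]$ volume one and write $f_U(g)=\int_{[U]}f(ug)\,du$. If $H$ is reductive, $\|\cdot\|$ denotes a height on $[H]_Z$. A function is rapidly decreasing if it is $O(\|h\|^{-A})$ for all $A$. Cusp forms are rapidly decreasing modulo the split centre, and so are their restrictions to reductive subgroups \cite{AGR}. We identify an automorphic representation with its space of smooth vectors, and write $\omega_\pi$ for the central character of $\pi$.

Let $M=GL_k$ over $K$, with centre $Z$, and let $\mu$ be a unitary character of $[Z]$. For a real number $A$ and an open compact subgroup $J$ of the finite adelic points of $M$, let $\CT_A^J$ be the Fr\'echet space of smooth right $J$-invariant functions on $[M]$, with central character $\mu$, all of whose right derivatives are $O(\|g\|^A)$. Put
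$$ \CT=\bigcup_J\bigcup_A\CT_A^J,\qquad \CS=\bigcup_J\bigcap_A\CT_A^J. $$
A linear form on $\CT$ is called continuous if it is continuous on every $\CT_A^J$. We write $R$ for right translation and $L^2$ for the space of square-integrable functions with central character $\mu$.

\subsection{Eisenstein series}

A \emph{datum} is a pair $(P,\sigma)$, where $P=LU$ is a proper parabolic subgroup of $M$ and $\sigma$ is a cuspidal representation of $L(\BA)$ on which $Z(\BA)$ acts by $\mu$. Data are taken up to $M(K)$-conjugacy. If $P$ is a Borel subgroup, we speak of a Borel datum. Let $H_P:M(\BA)\to\fa_P^M$ be the Harish-Chandra map modulo the centre. Let $I(\sigma)$ be the normalised smooth induction of $\sigma$, realised as a space of functions on $U(\BA)L(K)\bs M(\BA)$. For $\Phi\in I(\sigma)$ and $\beta\in C_c^\infty(\fa_P^M)$, we have the Eisenstein series $E(\Phi,\lambda)$ and the pseudo-Eisenstein series
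$$ \theta_{\beta,\Phi}(g)=\sum_{\gamma\in P(K)\bs M(K)}\beta(H_P(\gamma g))\Phi(\gamma g). $$
The latter belongs to $\CS$, and the sum of the absolute values of its terms is bounded \cite[II.1.10]{MW95}.

\begin{defn}\label{defmeet}
An $M(\BA)$-stable subspace $\Pi\subseteq\CS$ meets the datum $(P,\sigma)$ if there exist $f\in\Pi$, $\beta\in C_c^\infty(\fa_P^M)$ and $\phi\in\sigma$ such that
$$ \int_{[L]_Z}f_U(l)\,\beta(H_P(l))\,\ov{\phi(l)}\,dl\neq0. $$
\end{defn}

\begin{lem}\label{lemspec}
Let $\Pi\subseteq\CS$ be an $M(\BA)$-stable subspace which meets $(P,\sigma)$. If a continuous linear form $\ell$ on $\CT$ vanishes on $\Pi$, then it vanishes on all pseudo-Eisenstein series attached to $(P,\sigma)$.
\end{lem}

\begin{proof}
By Langlands' spectral decomposition \cite[VI.2]{MW95}, $L^2$ is a sum of direct integrals of representations unitarily induced from the discrete spectrum of Levi subgroups. These representations are irreducible \cite{Ber2, Vog, Bar}. They are pairwise inequivalent by the description of the discrete spectrum \cite{MW89} and the classification theorem of \cite{JS81}. Hence every closed invariant subspace of $L^2$ consists of the vectors supported on some measurable subset of the spectrum \cite[\S8.6]{Dix}. Let $\CH_\sigma$ be the direct integral attached to $(P,\sigma)$. It is the closed span of the wave packets $\int b(\lambda)E(\Phi,\lambda)\,d\lambda$, where $b$ is smooth and compactly supported on the imaginary axis, and $\Phi$ is finite under a maximal compact subgroup.

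For such $\Phi$, the map $\lambda\mapsto E(\Phi,\lambda)$ is meromorphic with values in $\CT$, and holomorphic on the imaginary axis; see \cite[Chapter IV]{MW95} and \cite{BL}. So for $f\in\Pi$ the function $\lambda\mapsto\int_{[M]_Z}\ov{f}\,E(\Phi,\lambda)$ is meromorphic. In the domain of convergence it unfolds to a Mellin transform of $f_U$. As $\Pi$ meets $(P,\sigma)$, it is not identically zero for some $f$ and $\Phi$. It is then nonzero almost everywhere on the imaginary axis, where it computes the spectral components of $f$. Consequently the closure of $\Pi$ in $L^2$ contains $\CH_\sigma$.

Let $\alpha\in C_c^\infty(M(\BA))$. The operator $R(\alpha)$ maps $L^2$ continuously into some $\CT_A^J$. Thus $\ell\circ R(\alpha)$ is continuous on $L^2$. It vanishes on $\Pi$, and hence on $\CH_\sigma$. Applying it to wave packets, we find $\ell(R(\alpha)E(\Phi,\lambda))=0$ on the imaginary axis, and then for all $\lambda$ by analytic continuation. Now $\theta_{\beta,\Phi}$ is the integral of $E(\Phi,\lambda)$ against the Fourier transform of $\beta$, over a vertical subspace in the domain of convergence. So $\ell(R(\alpha)\theta_{\beta,\Phi})=0$. By $L^2$-continuity this extends to all $\Phi\in I(\sigma)$. We conclude by letting $\alpha$ run through an approximate identity.
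\end{proof}

\subsection{Separation of orbits}

Let $H$ be a reductive $K$-group acting on a variety $X$, and let $Z$ be a central subgroup acting trivially. We suppose that $X$ is either a linear representation of $H$ or a flag variety. By a test function we mean a unitary character of $X(\BA)$ in the first case, and a smooth function on the compact space $X(\BA)$ in the second. In both cases a finite complex measure on $X(\BA)$ which annihilates all test functions is zero.

\begin{lem}\label{lemsep}
Let $(f_x)_{x\in X(K)}$ be continuous functions on $Z(\BA)\bs H(\BA)$ such that $f_{\gamma x}(\gamma h)=f_x(h)$ for $\gamma\in H(K)$, and such that $\sum_x|f_x|$ is integrable on $[H]_Z$. Suppose that
\begin{equation}\label{eqsep}
\int_{[H]_Z}\sum_{x\in X(K)}f_x(h)\,u(h^{-1}x)\,dh=0
\end{equation}
for all test functions $u$. Let $x\in X(K)$ have a reductive stabiliser $S$, with $S=H$ or $H^1(K,S)=1$. Then $\int_{[S]_Z}f_x(sh)\,ds=0$ for almost all $h\in H(\BA)$.
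\end{lem}

\begin{proof}
The left side of \eqref{eqsep} defines a finite measure on $X(\BA)$, which is zero by hypothesis. Restrict it to the $\sigma$-compact subset $H(\BA)x$. Only rational points of this subset contribute, and they form the single orbit $H(K)x$ by our assumption on $S$. The restricted measure is therefore the image of
$$ \Big(\int_{[S]_Z}f_x(sh)\,ds\Big)\,dh $$
under the continuous injection $S(\BA)\bs H(\BA)\to X(\BA)$, $h\mapsto h^{-1}x$. The lemma follows.
\end{proof}

Whenever we need $H^1(K,S)=1$, the group $S$ will be the unit group of a finite-dimensional algebra, so that Hilbert's Theorem 90 applies.

\subsection{Fourier coefficients}\label{ssec:fourier}

Let $\pi$ be a cuspidal representation of $GL_n(\BA)$, and let $Q=L_QU_Q$ be a parabolic subgroup. For a linear form $\xi$ on the abelianisation of $U_Q$ and $\varphi\in\pi$, put
$$ \varphi_\xi(g)=\int_{[U_Q]}\varphi(ug)\,\psi(\xi(u))^{-1}\,du. $$
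Suppose that $Q$ has $t\geq2$ blocks of equal size and that $\xi(u)=\sum_{i=1}^{t-1}\tr(\xi_iu_{i,i+1})$, where the matrices $\xi_i$ are invertible. We shall use the following two facts.

\begin{itemize}
\item[(F1)] There exists $\varphi\in\pi$ with $\varphi_\xi(1)\neq0$. Indeed $\pi$ is generic \cite{Sha}, and $\varphi_\xi$ is the neutral Fourier coefficient attached to the nilpotent orbit with all Jordan blocks of size $t$. For $GL_n$, every orbit in the closure of a maximal orbit supporting a nonzero Fourier coefficient also supports one \cite[\S1.2]{GGS}.

\item[(F2)] Suppose that $t=2$ and $n\geq4$. Let $M'\simeq GL_{n/2}$ be the stabiliser of $\xi$ in $L_Q$. Then the functions $\varphi_\xi|_{M'(\BA)}$ form an $M'(\BA)$-stable subspace of the space $\CS$ for $(M',\omega_\pi)$, and this subspace meets some Borel datum of $M'$. Indeed, these rapidly decreasing functions are the Shalika coefficients of \cite{JS90}. By \cite[\S\S5--7]{JS90}, their integral against the mirabolic Eisenstein series is an Euler product which is not identically zero. The mirabolic Eisenstein series is an iterated residue of Eisenstein series induced from a Borel subgroup. Hence the constant terms along that Borel subgroup do not all vanish.
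\end{itemize}

\section{\textbf{Orbits and stabilisers}}\label{secorb}

\subsection{Flags}

Let $E/K$ be an extension of degree $e\geq2$, and let $W=K^m\subseteq E^m$. The stabiliser of $W$ in the algebra $\Mat_m(E)$ is $\Mat_m(K)$. The stabiliser of a flag in the $K$-group $\Res_{E/K}GL_m$ is the unit group of its stabiliser in $\Mat_m(E)$.

\begin{lem}\label{lemflag}
\leavevmode
\begin{enumerate}
\item If $m=1$ or $e\geq3$, there is a complete flag of $K$-subspaces of $E^m$ whose stabiliser in $\Mat_m(E)$ is $K$.
\item If $e=2$, there is such a flag whose stabiliser is the algebra of diagonal matrices in $\Mat_m(K)$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the standard complete flag of $W$. Its stabiliser consists of the upper triangular matrices in $\Mat_m(K)$. This settles the case $m=1$. Write $E=K(\vartheta)$. If $e=2$, continue the flag by the opposite standard flag of $E^m/W\simeq\vartheta W$. This proves (2).

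If $e\geq3$, let $Y\in\Mat_m(K)$ be the lower triangular nilpotent Jordan block. Continue the flag in any way through the subspace
$$ W\oplus\{\vartheta w+\vartheta^2Yw:w\in W\}. $$
Since $1,\vartheta,\vartheta^2$ are linearly independent, a matrix in $\Mat_m(K)$ preserves this subspace if and only if it commutes with $Y$. It is then a polynomial in $Y$, and an upper triangular one is scalar.
\end{proof}

\subsection{Characters of unipotent radicals}\label{ssec:xi}

Let $K/F$ be an extension of degree $r\geq2$. We embed $K$ in $\End_F(K)$ by multiplication. If $r=2$, we write $x\mapsto\bar x$ for the conjugation of $K/F$.

\begin{lem}\label{lemxi}
There is an invertible $\xi_0\in\End_F(K)$ with $\tr(\xi_0x)=0$ for all $x\in K$, which moreover satisfies the following condition. If $r=2$, then $\xi_0$ is the conjugation. If $r\geq3$, then $K\cap\xi_0^{-1}K\xi_0=F$.
\end{lem}

\begin{proof}
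The case $r=2$ is clear. In general, the orthogonal complement $K^\perp$ of $K$ becomes over $\ov F$ the space of matrices with zero diagonal. It has dimension $r^2-r$, and the determinant is not identically zero on it. If $K_1=K\cap\xi_0^{-1}K\xi_0$ is not $F$, then $\xi_0x=\iota(x)\xi_0$ for all $x\in K_1$, where $\iota:K_1\to K$ is an $F$-embedding. There are finitely many pairs $(K_1,\iota)$. For each of them, this condition defines a subspace of dimension $r^2/[K_1:F]\leq r^2/2$. If $r\geq3$, this is less than $r^2-r$, so a general element of $K^\perp$ will do.
\end{proof}

Let $V=(K^a)^t$ with $t\geq2$, and view $M=GL_K(V)$ as an $F$-subgroup of $G=GL_F(V)$. Let $P=LU\subseteq M$ and $Q=L_QU_Q\subseteq G$ be the block upper triangular parabolic subgroups. Let $\xi_0$ act coordinatewise on $K^a$, and put
\begin{equation}\label{eqxi}
\xi(u)=\sum_{i=1}^{t-1}\tr_F(\xi_0u_{i,i+1}),\qquad u\in U_Q.
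\end{equation}
Then $\xi$ vanishes on $U$. An element $(g_1,\dots,g_t)\in L_Q$ fixes $\xi$ if and only if $g_{i+1}=\xi_0g_i\xi_0^{-1}$ for all $i$. So the stabiliser of $\xi$ in $L$ is
\begin{equation}\label{eqstab}
L_\xi=\begin{cases}\{(g,g,\dots,g):g\in GL_{a,F}\},&r\geq3;\\ \{(g,\bar g,g,\bar g,\dots):g\in\Res_{K/F}GL_a\},&r=2.\end{cases}
\end{equation}
In both cases $H_P$ vanishes on $L_\xi(\BA_F)$, and $[L_\xi]_{Z_G}$ has finite volume.

\section{\textbf{Statement of results}}\label{secsta}

\subsection{Restriction to an intermediate group}\label{ssec:res}

Let $K/F$ be an extension of degree $r\geq2$, and let $V$ be a $K$-vector space of dimension $k\geq2$. Put $G=GL_F(V)$ and $M=GL_K(V)$, with centres $Z_G$ and $Z$. Let $\pi$ be a cuspidal representation of $G(\BA_F)$. Let $\mu$ be a unitary character of $[Z]$ extending $\omega_\pi$. The group $[Z]_{Z_G}$ is compact. For $\varphi\in\pi$, put
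$$ \varphi^M(g)=\int_{[Z]_{Z_G}}\varphi(zg)\,\mu(z)^{-1}\,dz,\qquad g\in M(\BA_K). $$
These functions form an $M(\BA_K)$-stable subspace $\Pi$ of the space $\CS$ for $(M,\mu)$.

\begin{prop}\label{propres}
\leavevmode
\begin{enumerate}
\item The space $\Pi$ meets a Borel datum $\sigma=(\sigma_1,\dots,\sigma_k)$. One can choose $\sigma$ so that $\Pi$ also meets $(\sigma_i\cdot\nu^{n_i}\circ N_{K/F})_i$, for every unitary Hecke character $\nu$ of $F$ and all integers $n_i$ with sum zero.
\item Suppose that $k=2m$ with $m\geq2$, and let $P$ be of type $(m,m)$. Then $\Pi$ meets every datum $(P,\sigma_1\otimes\sigma_2)$.
\end{enumerate}
\end{prop}

\subsection{Periods on the intermediate group}

In the next two propositions, $K$ is any number field, $M=GL_k$ over $K$ with $k\geq2$, and $\mu$ is any unitary character of $[Z]$. Let $H\subseteq M$ be a connected reductive subgroup containing $Z$ such that $[H]_Z$ has finite volume. For a bounded continuous function $w$ on $[H]$ which transforms under $Z(\BA)$ by $\mu^{-1}$, put
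$$ \CP_w(f)=\int_{[H]_Z}f(h)w(h)\,dh,\qquad f\in\CS. $$
If $w$ is rapidly decreasing, the same formula defines a continuous linear form on $\CT$. If $H=\Res_{E/K}GL_m$ and $\chi$ is a unitary Hecke character of $E$, we write $\CP_\chi$ for $\CP_{\chi\circ\det}$ and $\chi_K$ for the restriction of $\chi$ to $\BA_K^\times$. In this case $\mu=\chi_K^{-m}$.

\begin{prop}\label{propeis}
\leavevmode
\begin{enumerate}
\item Suppose that some complete flag has stabiliser $Z$ in $H$, and that $w(1)\neq0$. For every Borel datum, $\CP_w$ is nonzero on some pseudo-Eisenstein series attached to it.
\item Let $H=\Res_{E/K}GL_m$ with $[E:K]=2$. Let $\tau$ be a cuspidal representation of $H(\BA)$. Let $w'$ be a bounded continuous function on $[H]$ with $w'(1)\neq0$, transforming under $Z(\BA)$ by $(\mu\omega_\tau)^{-1}$. For every Borel datum, there exists $\varphi'\in\tau$ such that $\CP_{\varphi'w'}$ is nonzero on some pseudo-Eisenstein series attached to it.
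\item Let $H$ be as in (2) and let $P$ be of type $(m,m)$. Let $\sigma_1$ be a cuspidal representation of $GL_m(\BA)$ and $\sigma_2=\sigma_1^\vee\otimes(\chi_K^{-1}\circ\det)$. Then $\CP_\chi$ is nonzero on some pseudo-Eisenstein series attached to $(P,\sigma_1\otimes\sigma_2)$.
\end{enumerate}
\end{prop}

Let $H=\Res_{E/K}GL_m$ with $[E:K]=e$, and let $v$ be a finite place of $K$. Let $\fs$ be the Bernstein component of $M(K_v)$ defined by supercuspidal representations $\rho_i$ of $GL_{k_i}(K_v)$, where $k_1+\dots+k_t=em$. We say that $\fs$ is \emph{non-critical} if
\begin{equation}\label{eqnc}
\chi_{K,v}^{\,j}\prod_{i\in S}\omega_{\rho_i}\ \text{ is nontrivial on }\CO_v^\times\quad\text{whenever}\quad\sum_{i\in S}k_i=ej\ \text{ with }0<j<m.
\end{equation}
Let $e_\fs$ be the idempotent of the Bernstein centre attached to $\fs$. On vectors of a given level it acts by convolution with a locally constant compactly supported function \cite{Ber1}. It therefore preserves every $M(\BA)$-stable subspace of $\CT$, and it is continuous on each $\CT_A^J$.

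\begin{prop}\label{propcont}
If $\fs$ is non-critical, then the linear form $f\mapsto\CP_\chi(e_\fs f)$ on $\CS$ extends to a continuous linear form on $\CT$.
\end{prop}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{ssec:deduce}

In the situation of Theorem \ref{thm1}, put $V=E^m$, $e=[E:K]$ and $k=em$. In both theorems, let $\mu$ be the inverse of the restriction of $\omega_\tau$ to $Z(\BA_K)$, and define $\Pi$ as in Section \ref{ssec:res}. The period of $\varphi\otimes\varphi'$ equals $\CP_{\varphi'}(\varphi^M)$. Suppose for a contradiction that $\CP_{\varphi'}$ vanishes on $\Pi$ for all $\varphi'\in\tau$.

\subsubsection{The case of cuspidal $\tau$} This includes Theorem \ref{thm2} and the case $m=1$ of Theorem \ref{thm1}. The forms $\CP_{\varphi'}$ are continuous on $\CT$. By Proposition \ref{propres}.(1) and Lemma \ref{lemspec}, they vanish on all pseudo-Eisenstein series attached to a certain Borel datum. For Theorem \ref{thm2}, this contradicts Proposition \ref{propeis}.(1). So it does for Theorem \ref{thm1} when $m=1$ or $e\geq3$, by Lemma \ref{lemflag}.(1). When $e=2$, it contradicts Proposition \ref{propeis}.(2) with $w'=1$.

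\subsubsection{The case $\tau=\chi\circ\det$ with $m\geq2$} It suffices to find a datum $(P,\sigma)$ and a place $v$ of $K$ such that
\begin{enumerate}
\item[(a)] $\Pi$ meets $(P,\sigma)$;
\item[(b)] $\CP_\chi$ is nonzero on some pseudo-Eisenstein series $\theta$ attached to $(P,\sigma)$;
\item[(c)] $\sigma_v$ is supercuspidal and defines a non-critical component $\fs$.
\end{enumerate}
Indeed, let $\ell$ be the extension of $\CP_\chi\circ e_\fs$ given by Proposition \ref{propcont}. It vanishes on $\Pi$ because $e_\fs\Pi\subseteq\Pi$. By (a) and Lemma \ref{lemspec}, $\ell(\theta)=0$. But $e_\fs$ acts as the identity on the representations induced from unramified twists of $\sigma_v$, so $e_\fs\theta=\theta$. This contradicts (b).

To arrange (c), we use the fact that the unit group at a finite place is a compact subgroup of the id\`ele class group. Its characters therefore extend to unitary Hecke characters.

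Suppose that $e\geq3$. Take $\sigma$ as in Proposition \ref{propres}.(1). Choose a finite place $v_0$ of $F$, unramified in $K$, above which $\sigma$ and $\chi$ are unramified, and let $v\mid v_0$. Choose $\nu$ whose restriction to $\CO_{v_0}^\times$ has order greater than $k$. Twist $\sigma$ using $\nu$ and $(n_i)=(1,\dots,1,1-k)$. Every proper nonempty partial sum of the $n_i$ is nonzero and less than $k$ in absolute value. Since the norm $\CO_v^\times\to\CO_{v_0}^\times$ is surjective, \eqref{eqnc} holds for the twisted datum. It satisfies (a) by Proposition \ref{propres}.(1), and (b) by Lemma \ref{lemflag}.(1) and Proposition \ref{propeis}.(1).

Suppose that $e=2$. Take a cuspidal representation $\sigma_1$ of $GL_m(\BA_K)$ which is supercuspidal at some finite place $v$; see for example \cite[\S4]{PSP}. After twisting it by a Hecke character, we may assume that $\omega_{\sigma_1}^2\chi_K^m$ is ramified at $v$. Put $\sigma_2=\sigma_1^\vee\otimes(\chi_K^{-1}\circ\det)$. Condition \eqref{eqnc} is empty if $m$ is odd. If $m=2j$, it concerns the character $\omega_{\sigma_1}\chi_K^j$ and its inverse, which are ramified at $v$. So (c) holds for $\sigma=\sigma_1\otimes\sigma_2$. Conditions (a) and (b) follow from Propositions \ref{propres}.(2) and \ref{propeis}.(3). \qed

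\section{\textbf{Unfolding}}\label{secunf}

\subsection{Cusp forms}

Let $K'/K$ be a finite extension of number fields, possibly trivial. Let $\tau$ be a cuspidal representation of $GL_n(\BA_{K'})$. We regard all groups as $K$-groups, and let $Z\simeq\BG_{m,K}$ be the group of scalars. Let $Q=L_QU_Q$ be a parabolic subgroup of $\Res_{K'/K}GL_n$. Let $L\subseteq L_Q$ be a reductive subgroup containing $Z$, and let $U\subseteq U_Q$ be a subgroup normalised by $L$. Let $w$ be a continuous function on $[L]$ which transforms under $Z(\BA)$ by $\omega_\tau^{-1}$ and is rapidly decreasing on $[L]_Z$.

\begin{lem}\label{lemunf}
Let $\xi$ be a $K$-linear form on the abelianisation of $U_Q$ which vanishes on $U$. Suppose that its stabiliser $L_\xi$ in $L$ is reductive, that $H^1(K,L_\xi)=1$, and that $[L_\xi]_Z$ has finite volume. If $\int_{[L]_Z}\varphi_U(l)w(l)\,dl=0$ for all $\varphi\in\tau$, then
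$$ \int_{[L_\xi]_Z}\varphi_\xi(s)w(s)\,ds=0\quad\text{for all }\varphi\in\tau. $$
\end{lem}

\begin{proof}
Let $U_Q=U^1\supseteq U^2\supseteq\cdots$ be the lower central series, and put $N_j=UU^j$. Consider the statement
\begin{equation}\tag{$\ast_j$}
\int_{[L]_Z}\varphi_{N_j}(l)w(l)\,dl=0\quad\text{for all }\varphi\in\tau.
\end{equation}
It holds for large $j$ by hypothesis. Assume $(\ast_{j+1})$ for some $j\geq1$. The group $N_{j+1}$ is normal in $N_j$, and the quotient is a vector group on which $L$ acts linearly. Let $X$ be its dual. We have the Fourier expansion
$$ \varphi_{N_{j+1}}(ul)=\sum_{x\in X(K)}\varphi_{j,x}(l)\,\psi(\langle x,u\rangle),\qquad u\in N_j(\BA), $$
where $\varphi_{j,x}(l)=\int_{[N_j]}\varphi(ul)\psi(\langle x,u\rangle)^{-1}du$.

All right derivatives of $\varphi$ are bounded. Conjugation by $l$ changes derivatives and levels by amounts polynomial in the height of $l$. Hence $\sum_x|\varphi_{j,x}(l)|\ll\|l\|^C$ for some $C$, and $\sum_x|\varphi_{j,x}w|$ is integrable on $[L]_Z$. Applying $(\ast_{j+1})$ to $R(u)\varphi$ and writing $lu=(lul^{-1})l$, we obtain
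$$ \int_{[L]_Z}\sum_{x\in X(K)}\varphi_{j,x}(l)\,w(l)\,\psi(\langle l^{-1}x,u\rangle)\,dl=0,\qquad u\in N_j(\BA). $$
This is \eqref{eqsep} for $f_x=\varphi_{j,x}w$. Lemma \ref{lemsep} with $x=0$ gives $(\ast_j)$.

By descending induction we reach $(\ast_2)$. We then take $j=1$ and apply Lemma \ref{lemsep} with $x=\xi$. It shows that $\int_{[L_\xi]_Z}\varphi_\xi(sl)w(sl)\,ds=0$ for almost all $l$. The integrand is bounded and continuous, so this holds for $l=1$.
\end{proof}

\subsection{Proof of Proposition \ref{propeis}}

Let $(P,\sigma)$ be a datum. Put $S=H\cap P$, and suppose that $S$ is reductive and contained in $L$, with $H^1(K,S)=1$. Suppose that $\CP_w$ vanishes on all $\theta_{\beta,\Phi}$. Let $X=M/P$. For $x=\gamma^{-1}P\in X(K)$, put
$$ f_x(h)=\beta(H_P(\gamma h))\,\Phi(\gamma h)\,w(h). $$
The sum $\sum_x|f_x|$ is bounded, hence integrable on $[H]_Z$. If $u$ is a smooth function on $X(\BA)$, then $g\mapsto\Phi(g)u(g^{-1}P)$ again belongs to $I(\sigma)$. So \eqref{eqsep} holds, and Lemma \ref{lemsep} applies at the base point of $X$. In each of the three cases below, the integral in its conclusion is continuous in $h$: either $[S]_Z$ has finite volume, or $\beta\circ H_P$ has compact support on it. We obtain
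\begin{equation}\label{eqinner}
\int_{[S]_Z}\beta(H_P(s))\,\Phi(s)\,w(s)\,ds=0\quad\text{for all }\beta\text{ and }\Phi.
\end{equation}

(1) Take for $P$ the stabiliser of the given flag. Then $S=Z$, and \eqref{eqinner} forces $w(1)=0$, a contradiction.

(2) Take for $P$ the stabiliser of the flag of Lemma \ref{lemflag}.(2). Then $S$ is the diagonal torus of $GL_{m,K}$. Suppose that the assertion fails. Fix $\beta$ and $\Phi$ with $\beta(0)\Phi(1)\neq0$, and put $w''(s)=\beta(H_P(s))\Phi(s)w'(s)$. This function has compact support on $[S]_Z$, and $w''(1)\neq0$. By \eqref{eqinner},
$$ \int_{[S]_Z}\varphi'(s)w''(s)\,ds=0\quad\text{for all }\varphi'\in\tau. $$
Apply Lemma \ref{lemunf} to $\tau$, with $K'=E$, the upper triangular Borel subgroup as $Q$, the torus $S$ as $L$, and $U=1$. Take for $\xi$ the standard non-degenerate linear form composed with $\tr_{E/K}$. Its stabiliser in $S$ is $Z$. We find $\varphi'_\xi(1)w''(1)=0$ for all $\varphi'\in\tau$. This is impossible because $\tau$ is generic.

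(3) Take for $P$ the stabiliser of $W=K^m$ in $E^m=W\oplus\vartheta W$. Then $S=GL_{m,K}$ is embedded diagonally in $L=GL_m\times GL_m$, and $H_P$ vanishes on $S(\BA)$. So \eqref{eqinner} says that
$$ \int_{[S]_Z}\phi_1(s)\phi_2(s)\chi_K(\det s)\,ds=0\quad\text{for all }\phi_1\in\sigma_1,\ \phi_2\in\sigma_2. $$
This fails for $\phi_1\neq0$ and $\phi_2=\ov{\phi_1}\cdot(\chi_K^{-1}\circ\det)$. \qed

\section{\textbf{Continuity of the period}}\label{seccont}

We now prove Proposition \ref{propcont}.

\subsection{Truncation}

For $0<j<m$, let $Q_j=L_jU_j$ be the stabiliser in $M$ of the span $E^j$ of the first $j$ standard basis vectors of $E^m$. Let $a_j(x)\in H$ act by the scalar $x$ on these vectors and trivially on the others. Fix a Borel subgroup $B$ of $M$ contained in all the $Q_j$. For $I\subseteq\{1,\dots,m-1\}$, put $Q_I=L_IU_I=\bigcap_{j\in I}Q_j$. The groups $Q_I\cap H$ are exactly the standard parabolic subgroups of $H$. For $j\in I$, the cocharacter $a_j$ is central in $L_I$.

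Arthur's partition \cite[Lemma 6.4]{Art} for $H$, with a fixed sufficiently regular parameter, gives characteristic functions $\kappa_I$ on $Z(\BA)(U_I\cap H)(\BA)(L_I\cap H)(K)\bs H(\BA)$ such that
$$ \sum_I\ \sum_{\delta\in(Q_I\cap H)(K)\bs H(K)}\kappa_I(\delta h)=1. $$
They have the following properties.
\begin{enumerate}
\item[(i)] For $j\in I$, the function $\kappa_I$ is invariant under left translation by $a_j(\CO_v^\times)$.
\item[(ii)] Modulo $Z(\BA)(Q_I\cap H)(K)$, every element of its support has the form $nay$. Here $n$ and $y$ lie in fixed compact subsets of $U_I(\BA)$ and $H(\BA)$, and $a=\prod_{j\in I}a_j(t_j)$, where the $t_j$ are real numbers bounded below by a positive constant.
\end{enumerate}
Put $Y_I=Z(\BA)(Q_I\cap H)(K)\bs H(\BA)$. Each $\kappa_I$ is integrable on $Y_I$ because $[H]_Z$ has finite volume. For $f\in\CS$, we have
\begin{equation}\label{eqpart}
\CP_\chi(f)=\sum_I\int_{Y_I}\kappa_I(h)f(h)\chi(\det h)\,dh.
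\end{equation}

Let $c_j$ be the operator $f\mapsto f_{U_j}$ on functions on $B(K)\bs M(\BA)$. These operators commute, and $\prod_{j\in I'}c_j$ is the constant term along $Q_{I'}$. Put
$$ f^I=\prod_{j\in I}(1-c_j)f. $$

\subsection{Vanishing of the boundary terms}

Let $f\in\CS$ satisfy $e_\fs f=f$. We claim that $f$ may be replaced by $f^I$ in the $I$-th term of \eqref{eqpart}. The constant terms of $f$ are bounded, so all the integrals involved converge absolutely. We have to show that
\begin{equation}\label{eqbdry}
\int_{Y_I}\kappa_I(h)f_{U_{I'}}(h)\chi(\det h)\,dh=0\quad\text{for }\emptyset\neq I'\subseteq I.
\end{equation}

Choose $j\in I'$. The linear form $f'\mapsto f'_{U_j}(1)$ on $e_\fs\CS$ factors through the Jacquet module along $Q_j(K_v)$. The Bernstein components of this Jacquet module are obtained by distributing the $\rho_i$ between the two blocks of $L_j$. Hence the compact group $a_j(\CO_v^\times)$ acts on it through characters $\prod_{i\in S}\omega_{\rho_i}$ with $\sum_{i\in S}k_i=ej$. Take $f'=R(g)f$. By \eqref{eqnc},
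$$ \int_{\CO_v^\times}f_{U_j}(a_j(x)g)\,\chi_{K,v}(x)^j\,dx=0,\qquad g\in M(\BA). $$
The same identity holds for $f_{U_{I'}}$, since $a_j(x)$ commutes with $U_{I'}\cap L_j$.

The integrand of \eqref{eqbdry} is left invariant under $(U_{I'}\cap H)(\BA)$. So the integral can be taken over
$$ Z(\BA)(U_{I'}\cap H)(\BA)(Q_I\cap L_{I'}\cap H)(K)\bs H(\BA). $$
The group $a_j(\CO_v^\times)$ acts on this space by left translation, preserving the measure and the function $\kappa_I$. Moreover $\chi(\det a_j(x))=\chi_{K,v}(x)^j$. Averaging over this action gives \eqref{eqbdry}.

\subsection{The extension}

Let $f\in\CT_A^J$ and $j\in I$. We apply the approximation by the constant term along $Q_j$ \cite[Lemma I.2.10]{MW95} to the function $\prod_{i\in I\setminus\{j\}}(1-c_i)R(y)f$. In the notation of (ii), it gives for every $A'$ a continuous seminorm $p$ on $\CT_A^J$ such that
$$ |f^I(nay)|\leq p(f)\,t_j^{-A'}\prod_{i\in I}(1+t_i)^{C}, $$
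where $C$ depends only on $A$. Choose $j$ so that $t_j$ is largest, and take $A'$ large. We see that $|f^I|$ is bounded on the support of $\kappa_I$ by a continuous seminorm of $f$. For $I=\emptyset$ this is also true, as the support is then compact. Therefore
$$ \ell(f)=\sum_I\int_{Y_I}\kappa_I(h)\,(e_\fs f)^I(h)\,\chi(\det h)\,dh $$
defines a continuous linear form on $\CT$. By \eqref{eqpart} and \eqref{eqbdry}, it agrees with $\CP_\chi\circ e_\fs$ on $\CS$. \qed

\section{\textbf{Proof of Proposition \ref{propres}}}\label{secres}

\subsection{Reduction to a stabiliser}

We return to the setting of Section \ref{ssec:res}. We use the notation of Section \ref{ssec:xi}, with $(a,t)=(1,k)$ for part (1) and $(a,t)=(m,2)$ for part (2). Let $\xi$ be given by \eqref{eqxi}.

Suppose that $\Pi$ does not meet a datum $(P,\sigma)$. Choose $\beta$ with $\beta(0)=1$. For $\phi\in\sigma$, the function $w(l)=\beta(H_P(l))\ov{\phi(l)}$ is rapidly decreasing on $[L]_{Z_G}$. Integrating first over $[Z]_{Z_G}$, we find
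$$ \int_{[L]_{Z_G}}\varphi_U(l)w(l)\,dl=\int_{[L]_Z}(\varphi^M)_U(l)w(l)\,dl=0,\qquad\varphi\in\pi. $$
We apply Lemma \ref{lemunf} to $\pi$, over the base field $F$. Since $H_P$ vanishes on $L_\xi(\BA_F)$, it gives
\begin{equation}\label{eqkey}
\int_{[L_\xi]_{Z_G}}\varphi_\xi(s)\,\ov{\phi(s)}\,ds=0\quad\text{for all }\varphi\in\pi,\ \phi\in\sigma.
\end{equation}
It remains to show that \eqref{eqkey} fails for the data in the proposition.

\subsection{Borel data}

Here $L$ is a torus. By \eqref{eqstab}, $L_\xi$ is $Z_G$ if $r\geq3$, and is isomorphic to $\Res_{K/F}\BG_m$ if $r=2$. In both cases $[L_\xi]_{Z_G}$ is compact and $L_\xi\cap Z=Z_G$. By (F1), some $\varphi_\xi$ is nonzero on $[L_\xi]$. So there is a unitary character $\eta$ of $[L_\xi]$, extending $\omega_\pi$, such that
$$ \int_{[L_\xi]_{Z_G}}\varphi_\xi(s)\,\eta(s)^{-1}\,ds\neq0. $$

Let $T'\subseteq L$ be the $F$-torus $L_\xi Z\simeq(L_\xi\times Z)/Z_G$. By Hilbert's Theorem 90, $[T']$ is the quotient of $[L_\xi]\times[Z]$ by $[Z_G]$. The characters $\eta$ and $\mu$ agree on $[Z_G]$, so they define a character of $[T']$. As $[T']$ is a closed subgroup of $[L]$, this character extends to a unitary character $\sigma$ of $[L]$. Then $(P,\sigma)$ is a Borel datum for which \eqref{eqkey} fails.

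The coordinates of an element of $L_\xi(\BA_F)$ or of $Z(\BA_K)$ all have the same norm to $F$. Hence the twists in part (1) do not change the restrictions of $\sigma$ to these groups, and \eqref{eqkey} fails for them as well. This proves (1).

\subsection{Data of type $(m,m)$}

Let $M'\simeq GL_F(K^m)\simeq GL_{mr}$ be the stabiliser of $\xi$ in $L_Q$, identified with its first block. It is an $F$-group with centre $Z_G$. By \eqref{eqstab}, its subgroup $L_\xi$ is $GL_{m,F}$ if $r\geq3$, and is $\Res_{K/F}GL_m$ if $r=2$. Let $\Pi'$ be the space of the restrictions to $M'(\BA_F)$ of the functions $\varphi_\xi$. By (F2), it meets a Borel datum $\sigma'$ of $M'$.

For $\phi_1\in\sigma_1$ and $\phi_2\in\sigma_2$, put
$$ w(s)=\ov{\phi_1(s)\,\phi_2(\xi_0s\xi_0^{-1})},\qquad s\in L_\xi(\BA_F). $$
This function is rapidly decreasing on $[L_\xi]_{Z_G}$. So the period $\CP_w$ over $L_\xi$ is a continuous linear form on the space $\CT$ for $(M',\omega_\pi)$. If \eqref{eqkey} holds, then every such $\CP_w$ vanishes on $\Pi'$. By Lemma \ref{lemspec} applied to $M'$, it then vanishes on all pseudo-Eisenstein series attached to $\sigma'$. We show that this is impossible, using Proposition \ref{propeis} for $M'$ over the field $F$.

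Suppose that $r\geq3$. By Lemma \ref{lemflag}.(1) for the extension $K/F$, some complete flag of $F$-subspaces of $K^m$ has scalar stabiliser in $\Res_{K/F}GL_m$, and hence in $L_\xi$. We can choose $\phi_1$ and $\phi_2$ with $w(1)\neq0$. This contradicts Proposition \ref{propeis}.(1).

Suppose that $r=2$. Fix $\phi_2$ with $\phi_2(1)\neq0$. We obtain a contradiction from Proposition \ref{propeis}.(2) for the extension $K/F$, with $\tau=\ov{\sigma_1}$ and $w'(s)=\ov{\phi_2(\bar s)}$.

Thus \eqref{eqkey} fails, and $\Pi$ meets $(P,\sigma_1\otimes\sigma_2)$. This proves (2). \qed

\begin{thebibliography}{99}

\bibitem{AP} U. K. Anandavardhanan and D. Prasad. A local-global question in automorphic forms. \emph{Compos. Math.}, 149:959--995, 2013.

\bibitem{Art} J. Arthur. A trace formula for reductive groups I. \emph{Duke Math. J.}, 45:911--952, 1978.

\bibitem{AGR} A. Ash, D. Ginzburg and S. Rallis. Vanishing periods of cusp forms over modular symbols. \emph{Math. Ann.}, 296:709--723, 1993.

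\bibitem{Bar} E. M. Baruch. A proof of Kirillov's conjecture. \emph{Ann. of Math.}, 158:207--252, 2003.

\bibitem{Ber1} J. Bernstein. Le ``centre'' de Bernstein (r\'edig\'e par P. Deligne). In \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}, 1--32. Hermann, 1984.

\bibitem{Ber2} J. Bernstein. $P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-archimedean case). In \emph{Lecture Notes in Math.} 1041, 50--102. Springer, 1984.

\bibitem{BL} J. Bernstein and E. Lapid. On the meromorphic continuation of Eisenstein series. \emph{J. Amer. Math. Soc.}, 37:187--234, 2024.

\bibitem{BS} M. Burger and P. Sarnak. Ramanujan duals II. \emph{Invent. Math.}, 106:1--11, 1991.

\bibitem{CL} P.-H. Chaudouard and H. Li. Une formule des traces pour les espaces sym\'etriques. Le cas de Guo-Jacquet. arXiv:2602.06617.

\bibitem{Dix} J. Dixmier. \emph{$C^*$-algebras}. North-Holland, 1977.

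\bibitem{FMW} B. Feigon, K. Martin and D. Whitehouse. Periods and nonvanishing of central $L$-values for $GL(2n)$. \emph{Israel J. Math.}, 225:223--266, 2018.

\bibitem{GGS} R. Gomez, D. Gourevitch and S. Sahi. Whittaker supports for representations of reductive groups. \emph{Ann. Inst. Fourier}, 71:239--286, 2021. Section numbers refer to arXiv:1610.00284.

\bibitem{Guo} J. Guo. On a generalization of a result of Waldspurger. \emph{Canad. J. Math.}, 48:105--142, 1996.

\bibitem{Jac} H. Jacquet. Sur un r\'esultat de Waldspurger. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 19:185--229, 1986.

\bibitem{JLR} H. Jacquet, E. Lapid and J. Rogawski. Periods of automorphic forms. \emph{J. Amer. Math. Soc.}, 12:173--240, 1999.

\bibitem{JS81} H. Jacquet and J. Shalika. On Euler products and the classification of automorphic forms II. \emph{Amer. J. Math.}, 103:777--815, 1981.

\bibitem{JS90} H. Jacquet and J. Shalika. Exterior square $L$-functions. In \emph{Automorphic forms, Shimura varieties, and $L$-functions, Vol. II}, 143--226. Academic Press, 1990.

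\bibitem{KR} S. Kudla and S. Rallis. A regularized Siegel-Weil formula: the first term identity. \emph{Ann. of Math.}, 140:1--80, 1994.

\bibitem{Li} H. Li. On certain identities between Fourier transforms of weighted orbital integrals on infinitesimal symmetric spaces of Guo-Jacquet. arXiv:2410.23648.

\bibitem{MOY} N. Matringe, O. Offen and C. Yang. Intertwining periods, $L$-functions and local-global principles for distinction of automorphic representations. arXiv:2509.00441.

\bibitem{MW89} C. M\oe glin and J.-L. Waldspurger. Le spectre r\'esiduel de $GL(n)$. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 22:605--674, 1989.

\bibitem{MW95} C. M\oe glin and J.-L. Waldspurger. \emph{Spectral decomposition and Eisenstein series}. Cambridge University Press, 1995.

\bibitem{PSP} D. Prasad and R. Schulze-Pillot. Generalised form of a conjecture of Jacquet and a local consequence. \emph{J. Reine Angew. Math.}, 616:219--236, 2008.

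\bibitem{Sha} J. Shalika. The multiplicity one theorem for $GL_n$. \emph{Ann. of Math.}, 100:171--193, 1974.

\bibitem{Vog} D. Vogan. The unitary dual of $GL(n)$ over an archimedean field. \emph{Invent. Math.}, 83:449--505, 1986.

\bibitem{Wal} J.-L. Waldspurger. Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie. \emph{Compositio Math.}, 54:173--242, 1985.

\bibitem{XZ} H. Xue and W. Zhang. Twisted linear periods and a new relative trace formula. \emph{Peking Math. J.}, 8:533--600, 2025.

\bibitem{Zyd} M. Zydor. Periods of automorphic forms over reductive subgroups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 55:141--183, 2022.

\end{thebibliography}

\end{document}
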